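\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amssymb,enumitem}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{defi}[equation]{Definition}
\newtheorem{rem}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Rad}{\mathrm{R}}

\begin{document}
\title[Dimension free waist inequalities]{From the Poincar\'e inequality to dimension free waist inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the powers of a probability measure on the line satisfy a dimension free form of Gromov's waist inequality if and only if the measure satisfies the Poincar\'e inequality. If $\lambda$ is the Poincar\'e constant, every continuous map from $\R^n$ to $\R^k$ has a fiber lying within distance $C\sqrt{k/\lambda}$ of most of the product measure. This order is optimal for every measure and every $k$. As an application, we answer a question of Klartag on the waists of convex bodies for simplices and for $\ell_p$ balls, $1\le p\le 2$.
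\end{abstract}
\maketitle

\section{Introduction}

In this paper $\R^n$ carries its Euclidean norm $|\cdot|$ and the associated distance $d$. The enlargement of a set $A\subset\R^n$ is $A_r=\{x;\ d(x,A)\le r\}$, with $d(x,\emptyset)=+\infty$. The letters $c,C$ denote positive universal constants, which may change from line to line. For a probability measure $\mu$ on $\R$, let $\lambda(\mu)\in[0,+\infty]$ be the best constant in the \emph{Poincar\'e inequality}
\begin{equation}\label{Poincare}
\lambda\,\Var_\mu(f)\le\int|\nabla^-f|^2\,d\mu,\qquad f \text{ Lipschitz}.
\end{equation}
Here $|\nabla^-f|(x)=\limsup_{y\to x}[f(y)-f(x)]_-/|y-x|$, which is $|f'(x)|$ when $f$ is smooth.

This constant governs the concentration of the product measures $\mu^n$. In the following statement, (i) is due to Gozlan, Roberto and Samson \cite{GRS15}, and (ii) goes back to Gromov and Milman \cite{GM83}. Both are proved in \cite{GRS15} on any Polish space. We write $\overline\Phi$ for the standard Gaussian tail function.

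\begin{thm}\label{GRS}
\begin{enumerate}[label=(\roman*)]
\item Let $r_o>0$ and $a_o<1/2$. If $\mu^n(A_{r_o})\ge1-a_o$ for all $n$ and all $A$ with $\mu^n(A)\ge1/2$, then $\sqrt{\lambda(\mu)}\ge\overline\Phi^{-1}(a_o)/r_o$.
\item If $\mu$ satisfies \eqref{Poincare} with $\lambda>0$, then $\mu^n(A_r)\ge1-Ce^{-c\sqrt\lambda r}$ for all $n$, all $r\ge0$ and all $A$ with $\mu^n(A)\ge1/2$.
\end{enumerate}
\end{thm}

Concentration of measure says that every continuous function has a level set which is close to most points. Gromov \cite{Gro03} discovered that in Gauss space this remains true for continuous \emph{maps}. Let $\gamma$ be the standard Gaussian measure on $\R$. His waist theorem states that for $k\le n$, every continuous $F:\R^n\to\R^k$ has a fiber $Z=F^{-1}(y)$ such that
\begin{equation}\label{Gromov}
\gamma^n(Z_r)\ge\gamma^k(\{|x|\le r\}),\qquad\forall r>0.
\end{equation}
To measure this phenomenon for a probability measure $m$ on $\R^n$, we introduce the \emph{waist radius} in codimension $k$,
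\[
\Rad_k(m)=\sup_F\ \inf_{y\in\R^k}\left(\int d^2\big(x,F^{-1}(y)\big)\,m(dx)\right)^{1/2},
\]
where the supremum runs over all continuous maps $F:\R^n\to\R^k$. By \eqref{Gromov}, $\Rad_k(\gamma^n)\le\sqrt k$ for all $n$.

The problem we consider is to describe the measures $\mu$ for which $\Rad_k(\mu^n)$ stays bounded as $n\to\infty$. For $k=1$ the answer is contained in Theorem \ref{GRS}. For $k\ge2$ the problem is topological: a fiber no longer separates the space, so isoperimetric and concentration inequalities do not apply to it directly. We show that the answer is nevertheless the same in every codimension.

\subsection{Main results}

\begin{thm}\label{main}
For every probability measure $\mu$ on $\R$ and every $k\ge1$,
\[
\frac14\sqrt{\frac{k}{\lambda(\mu)}}\ \le\ \sup_{n\ge1}\Rad_k(\mu^n)\ \le\ C\sqrt{\frac{k}{\lambda(\mu)}}.
\]
More generally, if $\mu_1,\dots,\mu_n$ all satisfy \eqref{Poincare} with a constant $\lambda>0$, then $\Rad_k(\mu_1\otimes\dots\otimes\mu_n)\le C\sqrt{k/\lambda}$.
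\end{thm}

The lower bound follows easily from Theorem \ref{GRS}. The substance of the theorem is the upper bound.

\begin{rem}
\begin{enumerate}
\item When $F$ is $1$-Lipschitz, the Poincar\'e inequality bounds the mean square of $F(x)-\int F\,d\mu^n$ by $k/\lambda$. This is a distance in the target. Theorem \ref{main} bounds a distance in the source, which is the larger of the two, and it assumes nothing on $F$ beyond continuity.
\item A separable metric space of covering dimension at most $k$ embeds into $\R^{2k+1}$. So the upper bound also holds for continuous maps into any such space.
\end{enumerate}
\end{rem}

Under a slightly stronger hypothesis we can also control small enlargements of the fiber, and hence its volume. Let $\omega_k$ be the volume of the unit ball of $\R^k$. The lower Minkowski content of $Z$ in codimension $k$ is
\[
m_k^+(Z)=\liminf_{r\to0}\frac{m(Z_r)}{\omega_kr^k}.
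\]
Recall that $\mu$ satisfies Cheeger's inequality with constant $h$ if every Borel set $A$ satisfies $\liminf_{r\to0}(\mu(A_r)-\mu(A))/r\ge h\min(\mu(A),1-\mu(A))$.

\begin{thm}\label{Cheeger}
Let $\mu_1,\dots,\mu_n$ be probability measures on $\R$ satisfying Cheeger's inequality with a constant $h>0$, and let $m$ be their product. Every continuous $F:\R^n\to\R^k$ has a fiber $Z$ such that
\[
m(Z_r)\ge\left(\frac{c\,h\,r}{\sqrt k}\right)^k,\qquad\forall\, 0<r\le\frac{\sqrt k}{h}.
\]
In particular, $m_k^+(Z)\ge(ch)^k$.
\end{thm}

The basic example is the two-sided exponential measure $\nu(dt)=\frac12e^{-|t|}dt$, for which $h=1$. The projection onto $k$ coordinates shows that the bound $c^k$ is then optimal up to the value of $c$.

The method also applies to some classical convex bodies.

\begin{thm}\label{bodies}
Let $K\subset\R^n$ be a body of volume one which is either a regular simplex or a dilate of the unit ball of $\ell_p^n$, $1\le p\le2$. Let $m$ be the Lebesgue measure on $K$. For $1\le k\le n$, every continuous $F:K\to\R^k$ has a fiber $Z$ with $m_k^+(Z)\ge c^k$.
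\end{thm}

\subsection{Alternative formulation in terms of enlargements}
Theorem \ref{main} yields a self improvement property: the weakest dimension free concentration for sets implies the optimal one for fibers.

\begin{cor}\label{equiv}
For a probability measure $\mu$ on $\R$, the following are equivalent.
\begin{enumerate}
\item There are $r_o>0$ and $a_o<1/2$ such that $\mu^n(A_{r_o})\ge1-a_o$ for all $n$ and all $A$ with $\mu^n(A)\ge1/2$.
\item The measure $\mu$ satisfies the Poincar\'e inequality with some constant $\lambda>0$.
\item There is $\lambda>0$ such that, for all $n$ and $k$, every continuous $F:\R^n\to\R^k$ has a fiber $Z$ with
\[
\mu^n\Big(Z_{C\sqrt{k/\lambda}+r}\Big)\ge1-Ce^{-c\sqrt\lambda r},\qquad\forall r\ge0.
\]
\item There are $k\ge1$, $r_o>0$ and $a_o<1/2$ such that, for all $n$, every continuous $F:\R^n\to\R^k$ has a fiber $Z$ with $\mu^n(Z_{r_o})\ge1-a_o$.
\end{enumerate}
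\end{cor}

\subsection{Tools}
The first tool is Gromov's localization method \cite{Gro03,Mem11,Kla17}. It uses a theorem of Borsuk--Ulam type to cut a convex set into almost $k$-dimensional convex pieces whose centers lie on one fiber of $F$. It gives no control on the size of the pieces.

The second tool is Lloyd's algorithm \cite{Llo82}, in its version for Bregman divergences \cite{BMDG05}. One step replaces a partition by the Voronoi partition of its barycenters. We insert such steps between the cuts. They preserve the symmetries needed for the Borsuk--Ulam theorem, and they decrease the mean size of the pieces. The outcome (Theorem \ref{localization}) is that it suffices to estimate \emph{self-consistent} decompositions, in which every point belongs to the piece with the nearest barycenter. The term is borrowed from principal curves \cite{HS89}. Voronoi partitions have been used in connection with waists in \cite{KHA14,AK20}.

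The third tool is a Jacobian inequality for monotone maps, in the spirit of \cite{Tal96,CE17}. For products of exponential measures it gives a quadratic bound, but only on the displacement of each coordinate away from the origin. No such bound holds in the other direction for general monotone maps, because Talagrand's inequality $\mathbf T_2$ fails for $\nu$. We recover the missing direction from the fact that the pieces are log-concave and centered at their barycenters.

We also use the following classical facts. A probability measure is called log-concave if it has a log-concave density on the affine hull of its support; Dirac masses are included.

\begin{thm}[Borell \cite{Bor74}, Fradelizi \cite{Fra97}]\label{facts}
\begin{enumerate}[label=(\roman*)]
\item Log-concavity is preserved by affine maps and by weak limits.
\item If $X$ is log-concave and $\mathbb P(|X|\le r)\ge3/4$, then $\E|X|^2\le Cr^2$. In particular, $\E|X|^2\le C(\E|X|)^2$.
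\item A log-concave probability density $f$ on $\R^l$ with barycenter $b$ satisfies $f(b)\ge e^{-l}\sup f$.
\end{enumerate}
\end{thm}

Section 2 compares our results with earlier work. Section 3 proves the localization theorem, and Section 4 estimates self-consistent decompositions of exponential measures. Theorem \ref{main} and Corollary \ref{equiv} are proved in Section 5, and Theorems \ref{Cheeger} and \ref{bodies} in Section 6.

\section{Comparison with other results}

\subsection{Gaussian versus exponential waists}
Inequality \eqref{Gromov} passes to Lipschitz images of Gaussian measures. This is how Klartag \cite{Kla17} found the waist of the cube. Akopyan and Karasev \cite{AK20} treated non isotropic Gaussian measures, and showed that the exact analogue of \eqref{Gromov} fails for many other radial measures.

Lipschitz images of Gaussian measures have subgaussian tails, so the exponential measure is out of reach of this argument. For $k=1$, the dimension free estimates are Talagrand's inequality for $\nu^n$ \cite{Tal91} and the tensorization of Cheeger's inequality by Bobkov and Houdr\'e \cite{BH97}. We are not aware of a published dimension free waist inequality for $\nu^n$ in any codimension $k\ge2$.

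In Gauss space, every convex piece is at least as concentrated as the whole measure. This is false for exponential measures, which explains the need for Lloyd's algorithm. Indeed, split $\R_+^{2n}$ into $n$ convex cells according to which of the sums $x_{2i-1}+x_{2i}$ is largest, and cut the $i$-th cell into segments parallel to $e_{2i-1}-e_{2i}$. The one-sided exponential product measure is uniform on each segment, and a typical segment has length of order $\log n$.

\subsection{A question of Klartag}
Klartag \cite[Theorem 1.3]{Kla17} proved that every convex body in $\R^n$ has a linear image of volume one on which every continuous map to $\R^k$ has a fiber of lower Minkowski content at least $c^{n-k}$. He raised the question of replacing $c^{n-k}$ by $c^k$. He pointed out that this would imply both the hyperplane conjecture and the Kannan--Lov\'asz--Simonovits conjecture. Proofs of the latter have recently appeared \cite{BKL26,BK26}; they concern codimension one, and we do not use them.

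Theorem \ref{bodies} gives the bound $c^k$, in all codimensions, for simplices and for $\ell_p$ balls with $1\le p\le2$. We do not settle the question for general convex bodies.

\subsection{Other metric spaces}
Unlike Theorem \ref{GRS}, Theorem \ref{main} cannot hold with universal constants on all metric spaces. A generic piecewise linear map from a metric graph to the plane has fibers with at most two points. Hence bounded degree expanders have a Poincar\'e constant bounded from below and an unbounded waist radius in codimension two. We do not know whether the qualitative equivalence between (2) and (4) in Corollary \ref{equiv} holds on every Polish space.

\section{Some properties of convex partitions}

In this section $K\subset\R^n$ is a convex body and $m$ is a log-concave probability measure with support $K$. We fix $\psi\in\mathcal C^2(\R^n)$ with positive definite Hessian, and we consider its Bregman divergence
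\[
D(x,b)=\psi(x)-\psi(b)-\langle\nabla\psi(b),x-b\rangle .
\]
There is $\kappa>0$ such that $D(x,b)\ge\kappa|x-b|^2$ on $K\times K$.

Let $\mathcal P(K)$ be the set of probability measures on $K$, which is compact for the weak topology. We write $b_\rho$ for the barycenter of $\rho\in\mathcal P(K)$. For all $b\in K$,
\begin{equation}\label{Pythagoras}
\int D(x,b)\,\rho(dx)=\int D(x,b_\rho)\,\rho(dx)+D(b_\rho,b).
\end{equation}
To a probability measure $\Pi$ on $\mathcal P(K)$ we attach random variables $(\rho,X,B)$ as follows: $\rho$ has law $\Pi$, the conditional law of $X$ given $\rho$ is $\rho$, and $B=b_\rho$. The \emph{energy} of $\Pi$ is $\En(\Pi)=\E\,D(X,B)$.

\begin{defi}
We call $\Pi$ a \emph{$k$-decomposition} of $m$ if $X$ has law $m$ and if, almost surely, $\rho$ is log-concave and supported in an affine subspace of dimension at most $k$. It is \emph{self-consistent} if moreover there is a compact set $\Sigma\subset K$ such that, almost surely, $B\in\Sigma$ and $D(X,B)=\min_{b\in\Sigma}D(X,b)$.
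\end{defi}

\begin{thm}\label{localization}
Let $F:K\to\R^k$ be continuous. There exist $y\in\R^k$, a $k$-decomposition $\Pi$ of $m$ for which $F(B)=y$ almost surely, and a self-consistent $k$-decomposition $\Pi^*$ of $m$, such that $\En(\Pi)\le\En(\Pi^*)$.
\end{thm}

The decomposition $\Pi^*$ is not claimed to have its barycenters on a fiber. It only serves to bound the energy of $\Pi$.

\subsection{A theorem of Borsuk--Ulam type}
Consider the binary tree of words $w$ in the letters $0,1$ of length $|w|\le N$. Let $G$ be its group of automorphisms as a rooted tree; it has $2^{2^N-1}$ elements. Let $\mathcal U$ be the set of families $u=(u_w)_{1\le|w|\le N}$ of points of the unit sphere $S^k\subset\R^{k+1}$ such that $u_{w1}=-u_{w0}$. The group $G$ acts on $\mathcal U$ by $(gu)_{gw}=u_w$. The next lemma is due to Gromov \cite{Gro03}; we recall its proof following \cite{Kla17}.

\begin{lem}\label{BU}
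Let $f_w:\mathcal U\to\R^k$, $|w|=N$, be continuous maps such that $f_{gw}(gu)=f_w(u)$ for all $g\in G$. Then there is $u\in\mathcal U$ at which all the $f_w(u)$ are equal.
\end{lem}

\begin{proof}
Let $E$ be the vector space of families $(z_w)_{1\le|w|\le N}$ in $\R^k$ with $z_{w1}=-z_{w0}$. The group $G$ acts on $E$ by linear isometries, and $\dim E=k(2^N-1)=\dim\mathcal U$. The action on the compact connected manifold $\mathcal U$ is free, since any $g\ne\mathrm{id}$ exchanges two sibling words.

Deleting the last coordinate of each $u_w$ defines a smooth equivariant map $\mathcal U\to E$. It has $0$ as a regular value, attained at $2^{2^N-1}$ points, that is, on a single orbit. By the parity principle \cite[Theorem 2.1]{Kla17}, the existence of such a map forces every continuous equivariant map $\mathcal U\to E$ to vanish somewhere.

Let $s_w(u)$ be the sum of the $f_{w'}(u)$ over the words $w'$ of length $N$ that begin with $w$, and set $z_{w0}=s_{w0}-s_{w1}=-z_{w1}$. This defines an equivariant map. At one of its zeros, an induction from the leaves to the root shows that all the $f_w(u)$ are equal.
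\end{proof}

\subsection{Cuts and Lloyd steps}
Assume that $k<n$. A \emph{partition of depth $j$} is a family $P=(P_w)_{|w|=j}$ of convex bodies with disjoint interiors and union $K$. Let $m_w$ be the normalized restriction of $m$ to $P_w$, and let $b_w$ be its barycenter. Since $b_w$ is interior to $P_w$, the points $b_w$ are distinct. We set
\[
\Pi_P=\sum_wm(P_w)\,\delta_{m_w},\qquad \En(P)=\En(\Pi_P),\qquad \En_0=\En(\delta_m).
\]
By \eqref{Pythagoras}, $\En(P)\le\En_0$.

For $J\subset\{1,\dots,n\}$ of cardinality $k+1$, let $\iota_J:\R^{k+1}\to\R^n$ be the corresponding coordinate embedding. Define
\[
\tau_J(\rho)=\min_{\theta\in S^k,\ t\in\R}\int|\langle x,\iota_J\theta\rangle-t|\,\rho(dx),\qquad \tau_J(P)=\int\tau_J\,d\Pi_P .
\]
The function $\tau_J$ is continuous and concave on $\mathcal P(K)$. By concavity, $\tau_J(P)$ does not increase when $P$ is refined.

If $\tau_J(\rho)=0$ for all $J$, then $\rho$ is supported in an affine subspace of dimension at most $k$. Indeed, an affine subspace of larger dimension projects onto $\R^J$ for some $J$.

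\smallskip
\emph{Cuts.} Given $u\in\mathcal U$, the $J$-cut of a partition $P$ of depth $j<N$ is the partition $P'$ of depth $j+1$ with cells
\[
P'_{w\epsilon}=\{x\in P_w;\ \langle x-b_w,\iota_Ju_{w\epsilon}\rangle\ge0\},\qquad\epsilon\in\{0,1\}.
\]
By \eqref{Pythagoras} and the Cauchy--Schwarz inequality,
\begin{align*}
\En(P)-\En(P')&=\sum_{w,\epsilon}m(P'_{w\epsilon})D(b_{w\epsilon},b_w)\ \ge\ \kappa\Big(\sum_{w,\epsilon}m(P'_{w\epsilon})|b_{w\epsilon}-b_w|\Big)^2\\
&\ge\kappa\Big(\sum_w\int_{P_w}|\langle x-b_w,\iota_Ju_{w0}\rangle|\,dm\Big)^2\ \ge\ \kappa\,\tau_J(P)^2 .
\end{align*}

Fix an integer $L\ge1$. A \emph{thinning} consists of $L$ successive $J$-cuts for each $J$, the sets $J$ being taken in a fixed order. Among the $L$ cuts associated with a given $J$, one decreases the energy by at most $\En_0/L$. Since later cuts only refine the partition, the output $Q$ of a thinning satisfies
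\begin{equation}\label{thin}
\tau_J(Q)\le\sqrt{\En_0/(\kappa L)},\qquad\forall J,
\end{equation}
whatever the input and whatever $u$.

\smallskip
\emph{Lloyd steps.} The Lloyd step replaces $P$ by the partition $P'$ of the same depth with cells
\[
P'_w=\{x\in K;\ D(x,b_w)\le D(x,b_{w'})\ \text{ for all } w'\}.
\]
For $w\neq w'$, the function $D(\cdot,b_w)-D(\cdot,b_{w'})$ is affine and non constant, because $\nabla\psi$ is injective. So the cells $P'_w$ are convex and have disjoint interiors. Each $P'_w$ contains a neighborhood of $b_w$, so $P'$ is a partition. By \eqref{Pythagoras},
\begin{equation}\label{Lloyd}
\En(P')\le\int\min_wD(x,b_w)\,m(dx)\le\En(P).
\end{equation}

Equip the set of convex bodies in $K$ with the distance $m(A\triangle A')$. Barycenters are continuous for this distance. Moreover, the trace on $K$ of a half-space depends continuously on its non zero normal vector and on its offset. Hence cuts and Lloyd steps are continuous in $(P,u)$. Both operations also commute with the relabelling of the cells and of the vectors $u_w$ by an element of $G$.

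\subsection{Proof of Theorem \ref{localization}}
If $k\ge n$, take $\Pi=\Pi^*=\delta_m$. Assume that $k<n$, fix $L\ge1$ and let $N=L(L+1)\binom n{k+1}$.

Given $u\in\mathcal U$, let $Q^1(u)$ be the thinning of the trivial partition. For $1\le j\le L$, let $Q^{j+1}(u)$ be obtained from $Q^j(u)$ by a Lloyd step followed by a thinning. The last partition $Q^{L+1}(u)$ has depth $N$. Its barycenters $b_w(u)$ are continuous in $u$ and satisfy $b_{gw}(gu)=b_w(u)$. By Lemma \ref{BU}, we can choose $u$ so that all the values $F(b_w(u))$ are equal to some $y_L\in F(K)$.

For this $u$, the energies $\En(Q^j)$ form a non increasing sequence in $[0,\En_0]$. So there is $j\le L$ with $\En(Q^j)-\En(Q^{j+1})\le\En_0/L$. Set $\Pi_L=\Pi_{Q^{L+1}}$ and $\Pi_L^*=\Pi_{Q^j}$, and let $\Sigma_L$ be the set of barycenters of $Q^j$. By \eqref{Lloyd},
\begin{equation}\label{almost}
\En(\Pi_L)\le\En(\Pi_L^*)\le\int\min_{b\in\Sigma_L}D(x,b)\,m(dx)+\frac{\En_0}{L}.
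\end{equation}

Now let $L\to\infty$. Along a subsequence, $y_L\to y$, $\Pi_L\to\Pi$ and $\Pi_L^*\to\Pi^*$ weakly, and $\Sigma_L\to\Sigma$ in the Hausdorff distance. The maps $\rho\mapsto b_\rho$, $\rho\mapsto\tau_J(\rho)$ and $\rho\mapsto\int D(x,b_\rho)\,d\rho$ are continuous, and the log-concave measures form a closed subset of $\mathcal P(K)$. By \eqref{thin}, both $\Pi$ and $\Pi^*$ are therefore $k$-decompositions of $m$. Furthermore,
\[
\int|F(b_\rho)-y|\,d\Pi=0,\qquad \int d(b_\rho,\Sigma)\,d\Pi^*=0,
\]
and \eqref{almost} becomes
\[
\En(\Pi)\le\En(\Pi^*)\le\int\min_{b\in\Sigma}D(x,b)\,m(dx).
\]
Under $\Pi^*$ we have $B\in\Sigma$, hence $D(X,B)\ge\min_{b\in\Sigma}D(X,b)$. The last inequality then forces equality almost surely, so $\Pi^*$ is self-consistent.\qed

\subsection{Two properties of decompositions}

\begin{lem}\label{pieces}
Let $\Pi$ be a $k$-decomposition of $m$.
\begin{enumerate}[label=(\roman*)]
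\item For $0<s\le1$, the law of $B+s(X-B)$ is at most $(e/s)^k\,m$.
\item For each $i$, the variable $V_i=X_i-B_i$ satisfies
\[
\E V_i^2\le C\,\E\big[(V_i)_+^2\,\1_{B_i\ge0}+(V_i)_-^2\,\1_{B_i<0}\big].
\]
\end{enumerate}
\end{lem}

\begin{proof}
We argue conditionally on $\rho$, and write $b=b_\rho$.

(i) Let $f$ be the density of $\rho$ on the affine hull of its support, which has dimension $l\le k$. By log-concavity and Theorem \ref{facts}(iii), the point $z=b+s(x-b)$ satisfies
\[
f(z)\ge f(b)^{1-s}f(x)^s\ge e^{-l}f(x).
\]
The density of $b+s(X-b)$ at $z$ is $s^{-l}f(x)\le(e/s)^kf(z)$. Integrating with respect to $\Pi$ gives the claim.

(ii) Given $\rho$, the variable $V_i$ is log-concave and centered, and $B_i$ is constant. Being centered, it satisfies $\E|V_i|=2\E(V_i)_+=2\E(V_i)_-$. By Theorem \ref{facts}(ii), $\E V_i^2$ is thus bounded both by $C\,\E(V_i)_+^2$ and by $C\,\E(V_i)_-^2$. We use the first bound when $B_i\ge0$ and the second one otherwise.
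\end{proof}

\section{Self-consistent decompositions of exponential measures}

For $\ell\ge1$, let $I=[-\ell,\ell]$ and let $\nu_I$ be the normalized restriction of $\nu$ to $I$. This section is devoted to the following estimate.

\begin{prop}\label{key}
Let $\psi(x)=\sum_{i=1}^n\psi_i(x_i)$, where $\psi_i\in\mathcal C^2(\R)$ satisfies
\begin{equation}\label{weight}
\psi_i''>0\qquad\text{and}\qquad\int_a^{a+1}\psi_i''\le1,\qquad\forall a\in\R.
\end{equation}
Then every self-consistent $k$-decomposition of $\nu_I^n$ has energy at most $Ck$.
\end{prop}

\subsection{Technical preparation}
In this paragraph $p:\R\to\R$ is non decreasing and equal to the identity outside a compact interval. We set
\[
v(t)=t-p(t),\qquad S(t)=\frac{t+p(t)}2,\qquad g=(v')_+,
\]
where derivatives are taken almost everywhere. We also set
\[
H(p)=\int_\R\big(|S(t)|-|t|-\log S'(t)\big)e^{-|t|}\,dt,\qquad \|f\|^2=\int_\R f^2(t)\,e^{-|t|}\,dt .
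\]
Since $p$ is non decreasing, $v'\le1$ and
\begin{equation}\label{onesided}
v(t')-v(t)\le\int_t^{t'}v'\le\int_t^{t'}g,\qquad\forall\, t\le t'.
\end{equation}

\begin{lem}\label{Hardy}
We have $\|g\|^2+\|v_+\1_{p\ge0}\|^2+\|v_-\1_{p\le0}\|^2\le C\,H(p)$.
\end{lem}

\begin{proof}
We start from the identity $|S|-|t|=-\frac12v\,\mathrm{sgn}(t)+2|S|\1_{tS<0}$. The function $v$ has bounded variation and compact support. An integration by parts and \eqref{onesided} give
\[
\int v\,\mathrm{sgn}(t)\,e^{-|t|}\,dt=\int e^{-|t|}\,dv(t)\le\int v'e^{-|t|}\,dt .
\]
Moreover $S'=1-v'/2$, and $-z-\log(1-z)\ge z_+^2/2$ for $z<1$. Therefore
\begin{equation}\label{deficit}
H(p)\ge\frac18\|g\|^2+2\int|S|\,\1_{tS<0}\,e^{-|t|}\,dt .
\end{equation}
This bounds $\|g\|^2$.

Let $a=\inf\{t\ge0;\ S(t)\ge0\}$. Since $S(t)-t/2$ is non decreasing, we have $S(t)\le-(a-t)/2$ for $0<t<a$. By \eqref{deficit},
\begin{equation}\label{anchor}
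H(p)\ge\int_0^a(a-t)e^{-t}\,dt\ge\frac1{2e}\min(a,1)^2.
\end{equation}

Suppose that $p(t)\ge0$ and $v(t)>0$. Then $t>0$, $S(t)\ge0$, $t\ge a$ and $v(t)\le t$. For $t'>a$ we have $S(t')\ge0$, that is, $v(t')\le2t'$. If $t>a$, letting $t'$ decrease to $a$ and using \eqref{onesided} gives $v(t)\le2a+\int_0^tg$. This also holds if $t=a$. Thus $v_+\1_{p\ge0}$ vanishes on $\R_-$ and
\[
v_+(t)\1_{p(t)\ge0}\le\min(t,2a)+U(t),\qquad t>0,\qquad\text{where } U(t)=\int_0^tg.
\]
By \eqref{anchor}, the first term satisfies
\[
\int_0^\infty\min(t,2a)^2e^{-t}\,dt\le4\min(a,1)^2\le8e\,H(p).
\]
For the second term, $\int_0^\infty U^2e^{-t}\,dt=2\int_0^\infty Ug\,e^{-t}\,dt$. The Cauchy--Schwarz inequality then gives $\int_0^\infty U^2e^{-t}\,dt\le4\|g\|^2\le32H(p)$.

This bounds $\|v_+\1_{p\ge0}\|^2$. The remaining term is obtained by replacing $p$ with $t\mapsto-p(-t)$, which leaves $H(p)$ unchanged.
\end{proof}

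\begin{lem}\label{weighted}
If $\psi_i$ satisfies \eqref{weight}, its Bregman divergence $D_i$ satisfies
\[
\int D_i(t,p(t))\,e^{-|t|}\,dt\le C\big(\|v\|^2+\|g\|^2\big).
\]
\end{lem}

\begin{proof}
By Taylor's formula,
\[
D_i(t,p(t))\le|v(t)|\int_{|s-t|\le|v(t)|}\psi_i''(s)\,ds.
\]
When $|v(t)|\ge1$, this is at most $3v(t)^2$ by \eqref{weight}.

For the other values of $t$, fix $j\in\mathbb Z$ and let $\delta_j=\sup_{[j,j+1]}\min(|v|,1)$. By Fubini's theorem,
\[
\int_j^{j+1}D_i(t,p(t))\,\1_{|v(t)|<1}\,dt\le2\delta_j^2\int_{j-1}^{j+2}\psi_i''\le6\delta_j^2 .
\]
Let $t\in[j,j+1]$. By \eqref{onesided}, $v(t)\le v(t')+\int_{j-1}^{j+2}g$ for all $t'\in[j-1,j]$. Likewise, $-v(t)\le-v(t')+\int_{j-1}^{j+2}g$ for all $t'\in[j+1,j+2]$. Averaging over $t'$ gives $\delta_j\le\int_{j-1}^{j+2}(|v|+g)$, and hence
\[
\delta_j^2\le6\int_{j-1}^{j+2}(v^2+g^2).
\]
The weight $e^{-|t|}$ varies by a bounded factor on $[j-1,j+2]$, so summing over $j$ completes the proof.
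\end{proof}

\subsection{Proof of Proposition \ref{key}}
Write $m=\nu_I^n$. Let $\Pi$ be a self-consistent $k$-decomposition of $m$, with associated set $\Sigma\subset I^n$.

\smallskip
\emph{Step 1: the projection onto $\Sigma$.} Let $\pi(x)$ be the lexicographically smallest minimizer of $D(x,\cdot)$ on $\Sigma$; the map $\pi$ is Borel. The function
\[
\varphi(x)=\psi(x)-\min_{b\in\Sigma}D(x,b)=\max_{b\in\Sigma}\big\{\psi(b)+\langle\nabla\psi(b),x-b\rangle\big\}
\]
is convex, and $\nabla\psi(b)$ is a subgradient of $\varphi$ at $x$ for every minimizer $b$. This has three consequences.

First, the minimizer is unique wherever $\varphi$ is differentiable. So $B=\pi(X)$ almost surely.

Second, $\psi_i'(\pi_i(x))$ is non decreasing in $x_i$. So is $\pi_i(x)$.

Third, by Alexandrov's theorem \cite[Theorem 14.25]{Vil09}, the selection $\nabla\psi\circ\pi$ of the subdifferential is differentiable almost everywhere, with symmetric non negative derivative $\nabla^2\varphi$. At such a point $\pi$ is differentiable, and $\nabla\pi=W^{-1}\nabla^2\varphi$, where $W$ is the diagonal matrix with entries $\psi_i''(\pi_i(x))$.

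Set $S(x)=(x+\pi(x))/2$, so that $\nabla S=\frac12W^{-1}(W+\nabla^2\varphi)$. Hadamard's inequality for the positive definite matrix $W+\nabla^2\varphi$ gives
\begin{equation}\label{Hadamard}
0<\det\nabla S\le\prod_{i=1}^n\partial_iS_i\qquad\text{almost everywhere.}
\end{equation}

\smallskip
\emph{Step 2: the Jacobian inequality.} By Lemma \ref{pieces}(i) with $s=1/2$, the image of $m$ under $S$ is at most $(2e)^km$. Let $f$ be the density of $m$, and let $A\subset I^n$ be a Borel set of differentiability points of $S$. The area formula \cite[3.1.8 and 3.2.5]{Fed69} gives
\[
m(A)\le(2e)^k\,m(S(A))\le(2e)^k\int_Af(S(x))\det\nabla S(x)\,dx .
\]
Hence $f\le(2e)^kf(S)\det\nabla S$ almost everywhere on $I^n$. Taking logarithms and using \eqref{Hadamard}, we obtain
\begin{equation}\label{Jacobian}
\sum_{i=1}^n\big(|S_i(x)|-|x_i|-\log\partial_iS_i(x)\big)\le2k\qquad\text{for $m$-almost every } x.
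\end{equation}

\smallskip
\emph{Step 3: conclusion.} Fix $i$ and the coordinates $x_j$, $j\ne i$. The map $x_i\mapsto\pi_i(x)$ is non decreasing from $I$ to $I$. Extended by the identity outside $I$, it is a function $p$ as in the previous paragraph. All the integrands in Lemmas \ref{Hardy} and \ref{weighted} vanish outside $I$, so both lemmas hold with $\nu_I$ in place of $e^{-|t|}dt$.

Apply Lemma \ref{Hardy}, integrate over the other coordinates and sum over $i$. With $V=X-B=X-\pi(X)$ and $g_i=(1-\partial_i\pi_i)_+$, inequality \eqref{Jacobian} yields
\[
\sum_{i=1}^n\E\Big[g_i(X)^2+(V_i)_+^2\,\1_{B_i\ge0}+(V_i)_-^2\,\1_{B_i\le0}\Big]\le Ck .
\]
By Lemma \ref{pieces}(ii), it follows that $\sum_i\E V_i^2\le Ck$. Finally, Lemma \ref{weighted}, integrated in the same way, gives
\[
\En(\Pi)=\sum_{i=1}^n\E\,D_i(X_i,B_i)\le C\sum_{i=1}^n\E\big[V_i^2+g_i(X)^2\big]\le Ck .\qed
\]

Combining Theorem \ref{localization} with Proposition \ref{key}, we get the following.

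\begin{cor}\label{exp}
Let $\psi$ be as in Proposition \ref{key} and let $F:I^n\to\R^k$ be continuous. There exist $y\in\R^k$ and a $k$-decomposition of $\nu_I^n$ such that $F(B)=y$ almost surely and $\E\,D(X,B)\le Ck$. In particular, taking $\psi(x)=|x|^2/2$, one can achieve $\E|X-B|^2\le C_0k$, where $C_0\ge1$ is universal.
\end{cor}

\section{Poincar\'e inequality and waists: proof of Theorem \ref{main}}

\subsection{Transport from the exponential measure}
Given a probability measure $\mu$ on $\R$, let $T:\R\to\R$ be a non decreasing map sending $\nu$ onto $\mu$. Under the Poincar\'e inequality $T$ need not be Lipschitz, which is why we work with Bregman divergences. The next lemma is a form of Muckenhoupt's condition \cite{Muc72}.

\begin{lem}\label{Muckenhoupt}
If $\mu$ satisfies \eqref{Poincare} with $\lambda=1$, then $T$ is locally absolutely continuous and $\int_a^{a+1}T'^2\le4e$ for all $a\in\R$.
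\end{lem}

\begin{proof}
Let $0\le a_0<\dots<a_l\le a_0+1$. Set
\[
x_j=T(a_j),\qquad\theta_j=\frac{x_j-x_{j-1}}{a_j-a_{j-1}},\qquad Q=\sum_{j=1}^l\theta_j^2(a_j-a_{j-1})=\sum_{j=1}^l\theta_j(x_j-x_{j-1}).
\]
Let $f$ be a smooth function such that $0\le f'\le\theta_j$ on each interval $(x_{j-1},x_j)$ and $f'=0$ elsewhere. Since $\mu((x_{j-1},x_j))\le\frac12e^{-a_0}(a_j-a_{j-1})$, we have
\[
\int f'^2\,d\mu\le\tfrac12e^{-a_0}Q.
\]
Since $\mu((-\infty,x_0])\ge\frac12$ and $\mu([x_l,\infty))\ge\frac12e^{-a_l}$, we also have
\[
\Var_\mu(f)\ge\tfrac14e^{-a_l}(f(x_l)-f(x_0))^2.
\]
The increment $f(x_l)-f(x_0)$ can be made arbitrarily close to $Q$, so \eqref{Poincare} gives $Q\le2e$.

The subdivision being arbitrary, F. Riesz's criterion shows that $T$ is absolutely continuous on $[a,a+1]$, with $\int_a^{a+1}T'^2\le2e$, whenever $a\ge0$. The same argument applies to unit intervals contained in $\R_-$, and the lemma follows.
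\end{proof}

\begin{lem}\label{maximal}
Let $T$ be as in Lemma \ref{Muckenhoupt} and let $0<\delta\le1$. There is a function $\psi_1$ satisfying \eqref{weight} whose Bregman divergence $D_1$ satisfies
\[
|T(t)-T(s)|^2\le C\big(D_1(t,s)+\delta\big),\qquad\forall s,t\in\R.
\]
\end{lem}

\begin{proof}
Let $\widetilde T$ be the convolution of $T$ with a smooth probability density supported in $[-\delta,\delta]$. By Lemma \ref{Muckenhoupt}, $|\widetilde T-T|\le\sqrt{4e\delta}$. Moreover, the function $q=\widetilde T'\ge0$ is bounded and Lipschitz, and $\int_a^{a+1}q^2\le4e$ for all $a$.

Let $q^*(r)$ be the supremum of the averages of $q$ over the intervals containing $r$. This function is Lipschitz, because $q$ is. Averages of $q$ over intervals of length at least $1$ are bounded by $C$. Hence on $[a,a+1]$ we have
\[
q^*\le C+\big(q\,\1_{[a-1,a+2]}\big)^*.
\]
By the Hardy--Littlewood maximal inequality in $L^2$, there is a universal constant $C_1$ such that $\int_a^{a+1}(1+q^{*2})\le C_1$ for all $a$. Choose $\psi_1$ with $\psi_1''=(1+q^{*2})/C_1$; it satisfies \eqref{weight}.

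For $r$ between $s$ and $t$, we have $q^*(r)\ge|\widetilde T(t)-\widetilde T(s)|/|t-s|$. Therefore
\[
D_1(t,s)=\int_s^t(t-r)\psi_1''(r)\,dr\ge\frac{|\widetilde T(t)-\widetilde T(s)|^2}{2C_1},
\]
which completes the proof.
\end{proof}

We shall remove the truncation by means of the following remark. If $F:\R^n\to\R^k$ is continuous and $y_\ell\to y$, then
\begin{equation}\label{lsc}
d\big(x,F^{-1}(y)\big)\le\liminf_{\ell\to\infty}d\big(x,F^{-1}(y_\ell)\big),\qquad\forall x\in\R^n.
\end{equation}
Indeed, any limit point of a sequence $z_\ell\in F^{-1}(y_\ell)$ belongs to $F^{-1}(y)$.

\subsection{From the Poincar\'e inequality to the waist inequality}
\begin{proof}[Proof of the upper bound in Theorem \ref{main}]
By scaling we may assume that $\lambda=1$. Let $T_i$ be the non decreasing map sending $\nu$ onto $\mu_i$. The map $\mathbf T(x)=(T_1(x_1),\dots,T_n(x_n))$ is continuous and sends $\nu^n$ onto $\mu_1\otimes\dots\otimes\mu_n$. Lemma \ref{maximal} with $\delta=1/n$ provides a function $\psi$ as in Proposition \ref{key} such that
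\[
|\mathbf T(x)-\mathbf T(b)|^2\le C\big(D(x,b)+1\big),\qquad\forall x,b\in\R^n.
\]

Let $F:\R^n\to\R^k$ be continuous. For each integer $\ell\ge1$, apply Corollary \ref{exp} to $F\circ\mathbf T$ on $I^n=[-\ell,\ell]^n$. We obtain $y_\ell$ and a decomposition such that $\mathbf T(B)\in F^{-1}(y_\ell)$ and $\E|\mathbf T(X)-\mathbf T(B)|^2\le Ck$. Since $\nu_I^n\ge\nu^n$ on $I^n$, this gives
\[
\int_{[-\ell,\ell]^n}d^2\big(\mathbf T(x),F^{-1}(y_\ell)\big)\,\nu^n(dx)\le Ck .
\]
Restricting the integral to $[-1,1]^n$ shows that all the fibers $F^{-1}(y_\ell)$ meet a fixed bounded set. So the sequence $(y_\ell)$ is bounded, and a subsequence converges to some $y$. By \eqref{lsc} and Fatou's lemma,
\[
\int d^2\big(x,F^{-1}(y)\big)\,(\mu_1\otimes\dots\otimes\mu_n)(dx)\le Ck .\qedhere
\]
\end{proof}

\subsection{From the waist inequality to the Poincar\'e inequality}
\begin{proof}[Proof of the lower bound in Theorem \ref{main}]
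Let $\sigma^2$ be the supremum of $\Var_{\mu^n}(f)$ over all $n$ and all bounded $1$-Lipschitz functions $f:\R^n\to\R$. Given such an $f$, the map
\[
F(x^1,\dots,x^k)=(f(x^1),\dots,f(x^k))
\]
is $1$-Lipschitz on $(\R^n)^k$. So $d(x,F^{-1}(y))\ge|F(x)-y|$, and $\Rad_k(\mu^{nk})^2\ge k\Var_{\mu^n}(f)$. Hence $\sup_n\Rad_k(\mu^n)\ge\sigma\sqrt k$.

It remains to see that $\sigma\ge1/(4\sqrt{\lambda(\mu)})$. This is clear if $\sigma=+\infty$, and also if $\sigma=0$, since $\mu$ is then a Dirac mass. Otherwise, let $\mu^n(A)\ge1/2$ and take $f=\min(d(\cdot,A),r)$. We get $\sigma^2\ge\frac12r^2(1-\mu^n(A_r))$, and in particular $\mu^n(A_{4\sigma})\ge7/8$. By Theorem \ref{GRS}(i),
\[
\sqrt{\lambda(\mu)}\ge\frac{\overline\Phi^{-1}(1/8)}{4\sigma}\ge\frac1{4\sigma}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{equiv}]
The implication $(1)\Rightarrow(2)$ is Theorem \ref{GRS}(i).

Assume (2). By Theorem \ref{main} and Markov's inequality, $F$ has a fiber $Z$ whose enlargement of radius $C\sqrt{k/\lambda}$ has measure at least $1/2$. Theorem \ref{GRS}(ii) then gives (3). Clearly (3) implies (4).

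Assume (4), and let $\mu^n(A)\ge1/2$. Take $F=(d(\cdot,A),0,\dots,0)$. There is a level set $Z=\{d(\cdot,A)=t\}$ with $\mu^n(Z_{r_o})\ge1-a_o>1/2$. The set $Z_{r_o}$ must meet $A$, so $t\le r_o$ and $Z_{r_o}\subset A_{2r_o}$. Thus (1) holds with the radius $2r_o$.
\end{proof}

\section{Volume of fibers: proofs of Theorems \ref{Cheeger} and \ref{bodies}}

We shall use Lemma \ref{pieces}(i) in the following form. For $0<s\le1$, set $Y_s=B+s(X-B)$. For every Borel set $A$,
\begin{equation}\label{tube}
\mathbb P(Y_s\in A)\ge\frac12\qquad\Longrightarrow\qquad m(A)\ge\frac12\Big(\frac se\Big)^k .
\end{equation}
We also recall that $\omega_k\le(2\pi e/k)^{k/2}$. Thus, if $m(Z_r)\ge(\theta r/\sqrt k)^k$ for all small $r$, then $m_k^+(Z)\ge(c\theta)^k$.

\subsection{Product measures}
\begin{proof}[Proof of Theorem \ref{Cheeger}]
By scaling we may assume that $h=1$. By \cite{BH97}, the non decreasing map sending $\nu$ onto $\mu_i$ is $1$-Lipschitz. So $m$ is the image of $\nu^n$ under a $1$-Lipschitz map, and it suffices to treat the case $m=\nu^n$.

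For each integer $\ell\ge1$, Corollary \ref{exp} gives a point $y_\ell$ and a $k$-decomposition of $\nu_I^n$ such that $F(B)=y_\ell$ and $\E|X-B|^2\le C_0k$. Let $r_o=\sqrt{2C_0k}$. With probability at least $1/2$ we have $|X-B|\le r_o$, and then $d(Y_s,F^{-1}(y_\ell))\le sr_o$. By \eqref{tube},
\[
\nu_I^n\big(F^{-1}(y_\ell)_r\big)\ge\frac12\Big(\frac r{e\,r_o}\Big)^k,\qquad\forall\,0<r\le r_o .
\]
As $\ell\to\infty$, we have $\nu_I^n\le(1+o(1))\nu^n$. In particular, the fibers $F^{-1}(y_\ell)$ meet a fixed bounded set, and we may assume that $y_\ell\to y$. By \eqref{lsc}, the upper limit of the sets $F^{-1}(y_\ell)_r$ is contained in $F^{-1}(y)_r$. So the inequality passes to the limit.
\end{proof}

\subsection{Convex bodies}
The usual maps sending exponential measures onto the bodies of Theorem \ref{bodies} are not Lipschitz. The next proposition shows that it is enough for them to be Lipschitz near typical points.

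\begin{prop}\label{transfer}
Let $m$ be the uniform probability measure on a convex body $K\subset\R^n$. Assume that $m$ is the image of $\nu^N$ under a continuous map $\Psi:\R^N\setminus\{0\}\to K$. Assume also that there are $\Lambda\ge1$ and a compact set $\Omega$ with $\nu^N(\Omega)\ge3/4$ such that
\begin{enumerate}[label=(\alph*)]
\item for every $x\in\Omega$, the closed ball with center $x$ and radius $\sqrt n/\Lambda$ avoids the origin, and $\Psi$ is $\Lambda$-Lipschitz on this ball;
\item the diameter of $\Psi(\Omega)$ is at most $\Lambda\sqrt n$.
\end{enumerate}
Then every continuous $F:K\to\R^k$ has a fiber $Z$ with $m_k^+(Z)\ge(c/\Lambda^2)^k$.
\end{prop}

\begin{proof}
Suppose first that $4C_0k\ge n/\Lambda^2$. Apply Theorem \ref{localization} to $m$ itself, with $\psi(x)=|x|^2$. By \eqref{Pythagoras}, (b) and Theorem \ref{facts}(ii),
\[
\E|X-B|^2\le\int|x-b_m|^2\,dm\le C\Lambda^2n\le C\Lambda^4k .
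\]
Markov's inequality and \eqref{tube} give the conclusion.

Suppose now that $4C_0k<n/\Lambda^2$. Choose $\ell$ so large that $\Omega\subset I^N$ and $\nu_I^N\le2\nu^N$. By Tietze's theorem, there is a continuous map $\widetilde F:\R^N\to\R^k$ which agrees with $F\circ\Psi$ on the compact set $\Omega_{\sqrt n/\Lambda}$. Corollary \ref{exp} provides $y$ and a $k$-decomposition of $\nu_I^N$ with $\widetilde F(B)=y$ and $\E|X-B|^2\le C_0k$.

With probability at least $1/2$, we have both $X\in\Omega$ and $|X-B|\le2\sqrt{C_0k}$. On this event, $B$ and $Y_s$ belong to the ball of (a) centered at $X$. Hence $\Psi(B)\in Z:=F^{-1}(y)$ and $|\Psi(Y_s)-\Psi(B)|\le2\Lambda s\sqrt{C_0k}$. Applying \eqref{tube} to $\nu_I^N$, we get
\[
m\big(Z_{2\Lambda s\sqrt{C_0k}}\big)\ge\frac14\Big(\frac se\Big)^k,\qquad\forall\, 0<s\le1,
\]
and the conclusion follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bodies}]
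Let $T_p$ be the increasing map sending $\nu$ onto the probability measure with density proportional to $e^{-|t|^p}$. These measures are symmetric and log-concave, with densities bounded from below at the origin uniformly in $p\in[1,2]$. So they satisfy Cheeger's inequality with a universal constant, and $T_p$ is $C$-Lipschitz. Also $T_p(0)=0$.

For $x\in\R^{n+1}\setminus\{0\}$, set
\[
\xi=(T_p(x_1),\dots,T_p(x_n)),\qquad\Gamma=\sum_{i=1}^n|\xi_i|^p+|x_{n+1}|,\qquad\Psi(x)=\Big(\frac n\Gamma\Big)^{1/p}\xi .
\]
By \cite[Theorem 1]{BGMN05}, $\Psi$ sends $\nu^{n+1}$ onto the uniform measure on $n^{1/p}B_p^n$, where $B_p^n$ is the unit ball of $\ell_p^n$. For the simplex we take $p=1$ and
\[
\Psi(x)=\frac{n+1}\Gamma\,(|x_1|,\dots,|x_{n+1}|).
\]
This map sends $\nu^{n+1}$ onto the uniform measure on the regular simplex $\{z\in\R_+^{n+1};\ \sum z_i=n+1\}$.

Under $\nu^{n+1}$, the variable $\Gamma$ has the gamma distribution with parameter $n/p+1$. So $\E[1/\Gamma]=p/n\le2/n$. Also $\E|x|^2\le4n$. By Markov's inequality, the set
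\[
\Omega=\{|x|^2\le32n,\ \Gamma\ge n/16\}
\]
has measure at least $3/4$.

On the ball $\{|x|\le7\sqrt n\}$ we have $|\xi|\le C\sqrt n$ and, almost everywhere,
\[
|\nabla\Gamma|^2\le1+C\sum_i|\xi_i|^{2p-2}\le1+C(n+|\xi|^2)\le Cn .
\]
So, for a large enough universal $\Lambda$, we have $\Gamma\ge n/32$ on $\Omega_{\sqrt n/\Lambda}$. On this set, in both cases, $|\Psi|\le C\sqrt n$ and
\[
\|\nabla\Psi\|\le C\Big(\frac n\Gamma\Big)^{1/p}\Big(1+\frac{\sqrt n\,|\nabla\Gamma|}\Gamma\Big)\le C\qquad\text{almost everywhere.}
\]
After increasing $\Lambda$ if necessary, Proposition \ref{transfer} applies with a universal constant.

Finally, these bodies have volume at least one: $n^{1/p}B_p^n$ contains $[-1,1]^n$, and the simplex has volume $(n+1)^{n+1/2}/n!$. Shrinking a body can only increase the content $m_k^+$ of a subset, computed with respect to the uniform probability measure. So the bound holds for their dilates of volume one.
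\end{proof}

\end{document}
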